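\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\excur}{\mathcal{E}_\ell}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}

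\title{Brownian motion on the unbounded components of smooth Gaussian fields in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a smooth Gaussian field on $\R^d$, $d\geq 3$, for instance the Bargmann-Fock field. At a supercritical level the excursion set $\{f\geq-\ell\}$ has an unbounded component. When both phases are supercritical, so does the level set $\{f=-\ell\}$. We study Brownian motion on these random manifolds. We prove that at every such level, and for almost every realization of $f$, it converges under diffusive scaling to a non-degenerate Brownian motion of $\R^d$. In particular, Brownian motion on the unbounded nodal surface of the Bargmann-Fock field in $\R^3$ has a three-dimensional scaling limit. We also determine the growth of the Poincar\'e constant at scale $R$. It is of order $R^2$ when $d=3$, as in Bernoulli percolation. When $d\geq4$ the analogy with Bernoulli percolation breaks down: the constant is not $O(R^2)$, and it equals $R^{d(n-2)/2+o(1)}$, where $n$ is the dimension of the manifold.
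\end{abstract}

\tableofcontents

\section{General introduction and notations}

The subject of this paper is diffusion inside the random sets defined by a smooth Gaussian field. We begin with the discrete model which serves as a guide. Supercritical Bernoulli percolation on $\Z^d$ has a unique infinite cluster, and Antal and Pisztora \cite{AP} showed that its chemical distance is comparable to the Euclidean distance. Their estimate was an input of the later works which led to the following description.

\begin{theorem}[\cite{SS,BB,MP} and \cite{MR,Bar}]\label{thm:bernoulli}
Let $d\geq2$ and $p>p_c(d)$. Almost surely, simple random walk on the infinite cluster converges under diffusive scaling to a non-degenerate Brownian motion, and at every large scale $R$ the cluster satisfies a Poincar\'e inequality with a constant of order $R^2$.
\end{theorem}

We ask whether this remains true in the continuum. We will see that the first half always does, and that in dimension $d\geq3$ the second half does if and only if $d=3$.

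Throughout the paper $d\geq3$, $W$ is a white noise on $\R^d$ and $f:=q\ast W$, where $q$ is as follows.

\begin{assumption}\label{a:q}
The function $q:\R^d\to[0,\infty)$ is isotropic, of class $\mathcal C^\infty$, and not identically zero. All its partial derivatives are in $L^2(\R^d)$. For some $\beta>d$ we have $\max(q(x),|\nabla q(x)|)=O(|x|^{-\beta})$.
\end{assumption}

This is the assumption of Vernotte \cite{Ver}, with $\mathcal C^\infty$ in place of $\mathcal C^{10}$. The field $f$ is almost surely smooth, and it is stationary, isotropic and mixing. The choice $q(x)=(2/\pi)^{d/4}e^{-|x|^2}$ gives the Bargmann-Fock field.

We write $B_R(y):=y+[-R,R]^d$, $B_R:=B_R(0)$ and $Q_z:=B_{1/2}(z)$, while $B(x,r)$ is an open Euclidean ball. The \textit{excursion set} at level $\ell$ is $\excur(f):=\{f\geq-\ell\}$. The \textit{critical level} $\ell_c$ is the supremum of the levels at which it almost surely has no unbounded component. The only percolation result used in our proofs is the following.

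\begin{theorem}[{\cite[Theorem 1.2]{Sev1}}]\label{thm:severo}
Let $\ell>\ell_c$. For some $a>0$, the set $\excur(f)\cap(\R^2\times[0,a]^{d-2})$ almost surely has an unbounded component. Moreover there is $c>0$ such that, for $R\geq1$,
\[
\Prob\big(B_R\text{ meets no unbounded component of }\excur(f)\big)\leq e^{-cR^{d-1}}.
\]
\end{theorem}

Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved that $\ell_c<0$ when $\beta$ is large enough, in particular for the Bargmann-Fock field. There is then an interval of levels around $0$ at which the level set itself percolates. We set $g:=f+\ell$ and we treat two cases together:
\begin{enumerate}
\item[(E)] $\ell>\ell_c$, \quad $\cM:=\{g\geq0\}$, \quad $n:=d$;
\item[(Z)] $|\ell|<-\ell_c$, \quad $\cM:=\{g=0\}$, \quad $n:=d-1$.
\end{enumerate}
Almost surely $\cM$ is a smooth closed submanifold of $\R^d$ of dimension $n$, with boundary in case (E). It has a unique unbounded component \cite{Sev2}, which we call $X$. We equip $X$ with the induced Riemannian metric and denote its volume measure by $m$. Gradients of functions on $X$ are tangential gradients.

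\begin{definition}
\textit{Brownian motion on $X$} is the diffusion $(Y_t)_{t\geq0}$ generated by one half of the Laplace-Beltrami operator of $X$, with normal reflection at the boundary in case (E). Its law, for a fixed realization of $f$ and a starting point $x$, is denoted by $P_x$.

The \textit{Poincar\'e constant} $\cP(R)$ is the smallest number such that, for all $v\in H^1_{\rm loc}(X)$,
\[
\inf_{a\in\R}\int_{X\cap B_R}(v-a)^2\,dm\leq\cP(R)\int_{X\cap B_{2R}}|\nabla v|^2\,dm .
\]
\end{definition}

Our two main theorems hold under Assumption \ref{a:q}, in both cases (E) and (Z).

\begin{theorem}\label{thm:qip}
There is a deterministic $\sigma>0$ such that the following holds almost surely. For every $x\in X$, the law under $P_x$ of $(\eps Y_{t/\eps^2})_{t\geq0}$ converges, as $\eps\to0$, to that of a Brownian motion of $\R^d$ with covariance $\sigma^2\,\mathrm{Id}$. Moreover $Y$ is transient.
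\end{theorem}

\begin{theorem}\label{thm:poincare}
The following holds almost surely.
\begin{enumerate}[label=(\roman*)]
\item If $d=3$, then $cR^2\leq\cP(R)\leq CR^2$ for all large $R$, with deterministic $c,C>0$.
\item If $d\geq4$, then $\cP(R)=R^{d(n-2)/2+o(1)}$ and $\limsup_{R\to\infty}R^{-d(n-2)/2}\,\cP(R)=\infty$. In particular $\cP(R)/R^2$ is unbounded.
\item If $n\geq4$, then $\sup_{x\in X\cap B_R}P_x(|Y_{R^2}-x|\leq4)\to1$ as $R\to\infty$.
\end{enumerate}
\end{theorem}

Let us comment on these statements. For $d=3,4,5,6$, the exponent of $\cP(R)$ is $2,4,\frac{15}2,12$ for the excursion set and $2,2,5,9$ for the level set. The reason is that there is no minimal scale in the continuum. Near a saddle point where $g=\tau^2$, the manifold may have a neck of width $\tau$ and conductance $\tau^{n-2}$. The thinnest neck in $B_R$ has width about $R^{-d/2}$, so the time needed to leave a pocket behind it is about $R^{d(n-2)/2}$. The theorem says that only this time and the diffusive time $R^2$ matter. By (iii), the convergence in Theorem \ref{thm:qip} is far from uniform in the starting point when $n\geq4$.

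The closest earlier work on this model is \cite{Ver}. It bounds the chemical distance in $\excur(f)$ by the Euclidean distance times a power of a logarithm, for $\ell>-\ell_c$, and it points out two obstacles to going further. The first is that local uniqueness of large clusters was only available for $\ell>-\ell_c$. This range excludes every level at which the level set percolates. The limit theorems of \cite{McA,CLSX} for the unbounded component are set in the same framework, and local uniqueness for all $\ell>\ell_c$ is predicted in \cite{DRRV,Sev1}. The second obstacle is that level sets may be very contorted at small scales. We have to overcome both. We prove local uniqueness with a superpolynomial error, which is enough for our purpose. We do not obtain an exponential error, and we say nothing about the level $\ell_c$ itself.

Diffusions have been studied in other random media. For the Boolean model, an annealed invariance principle is due to Tanemura \cite{Tan}. The quenched theorem of Takeuchi \cite{Tak} assumes a uniform isoperimetric inequality for small sets, which necks violate. For ergodic conductances, the theorems of \cite{ADS,CD,BS} assume negative moments which our necks do not have in high dimension. Arbitrarily weak bonds are allowed in \cite{Mat,BP,ABDH}, but there the conductances are independent. The role of necks in continuum transport was predicted in \cite{HFS}. The effect of traps on the spectral gap and on the heat kernel of conductance models is the subject of \cite{FM,BBHK}. We know of no earlier invariance principle on an unbounded level set of a Gaussian field.

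The proof is organized as follows. Section \ref{sec:2} establishes local uniqueness. In Section \ref{sec:3} we cut $X$ into cells adapted to its necks. We then surround each point by a box whose faces avoid all the thin necks. By the maximum principle, this controls harmonic functions inside the box however thin the enclosed necks are. In Section \ref{sec:4} we feed this control into a Moser iteration and prove Theorem \ref{thm:qip}. In Section \ref{sec:5} we count the necks, construct traps, and prove Theorem \ref{thm:poincare}.

The constants $c,C>0$ may depend on $d$, $q$ and $\ell$, and may change from line to line. Events indexed by $R$ hold \textit{with overwhelming probability} (w.o.p.) if their complements have probability $O(R^{-a})$ for every $a>0$.

\section{On local uniqueness at a fixed level}\label{sec:2}

In this section distances and diameters are measured in the sup-norm. Our goal is the following statement.

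\begin{proposition}\label{prop:unique}
In both cases $\cM$ almost surely has exactly one unbounded component $X$. With overwhelming probability, $X$ meets $B_R$ and $X\cap B_R$ lies in a single component of $X\cap B_{10R}$.
\end{proposition}

We first extract from $f$ some hidden Bernoulli variables. We use most of them to build a dense cluster, by the merging argument of Benjamini and Tassion \cite{BT}, which was brought to Gaussian fields in \cite{DGRS}. We use the remaining ones to show that every long path is connected to this cluster. The principle that two clusters which come close many times should merge is classical, see \cite{Hut,DERST}. Here a cluster cannot be explored without revealing the whole field, so we replace exploration by a weighted counting argument.

\subsection{Preliminaries}

We measure the local size of $g$ by
\[
\Lambda(x):=\sup_{y\in\R^d}e^{-|x-y|}\big(1+|g(y)|+|\nabla g(y)|+|\nabla^2g(y)|\big),
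\]
where $|x-y|$ is the Euclidean distance. The function $\log\Lambda$ is $1$-Lipschitz.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}[label=(\roman*)]
\item With overwhelming probability, $\Lambda\leq\log R$ on $B_R$.
\item For finite $S\subset\Z^d$ and $t\geq C$, we have $\Prob(\inf_{Q_i}f\leq-t\text{ for all }i\in S)\leq e^{-ct^2|S|}$.
\item Let $L\geq1\geq\lambda>0$, and assume that $k=1$, or that $u\geq C$ and $k\leq\sqrt u$. The probability that $\Lambda\leq L$ on $B_{10L}$, and that $|g|+|\nabla g|\leq\lambda$ at $k$ points of $B_{10L}$ with mutual distances at least $u$, is at most $(CL^{2d}\lambda)^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from the Borell-TIS inequality on each unit cube. The covariances of $(f,\nabla f)$ at distance $x$ are $O(|x|^{-\beta})$, which is summable. Hence $\sum_{i\in S}\sup_{Q_i}(-f)$ is the supremum of a Gaussian process with variance at most $C|S|$. Its mean is at most $C|S|$, so Borell-TIS gives (ii).

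For (iii), round the $k$ points to a grid of mesh $\lambda/L$. There are at most $(CL^2/\lambda)^{dk}$ possible results, and $|g|+|\nabla g|\leq C\lambda$ at the rounded points. The covariance matrix of $(g,\nabla g)$ at these points is bounded below by $c\,\mathrm{Id}$, since its off-diagonal blocks have row sums at most $Cku^{-\beta}$. Each $k$-tuple therefore has probability at most $(C\lambda^{d+1})^k$.
\end{proof}

The next lemma uses band-limited shifts, as in \cite{Sev2}.

\begin{lemma}\label{lem:decomp}
There is a Schwartz function $h>0$ with the following properties. The product of $h$ with any polynomial belongs to the Cameron-Martin space of $f$. Moreover, with $h_i:=h(\cdot-i)$, the field $f$ has the law of
\[
f_0+\sum_{i\in\Z^d}\xi_ih_i,
\]
where the $\xi_i$ are independent standard Gaussians and $f_0$ is an independent smooth Gaussian field. The pair $(f_0,\xi)$ is stationary and mixing under $\Z^d$.
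\end{lemma}

\begin{proof}
The Fourier transform $\hat q$ is continuous and $\hat q(0)>0$. Choose a closed ball $U\subset(-\frac12,\frac12)^d$ centered at $0$ on which $\hat q>0$. Let $b\neq0$ be a real Schwartz function with $\hat b$ supported in $\frac12U$, and let $h$ be a small multiple of $b^2\ast e^{-|\cdot|^2}$. The product of $h$ with a polynomial has a smooth Fourier transform supported in $U$. It is thus of the form $q\ast\psi$ with $\psi\in L^2$, which is the first claim.

For $h$ itself we may assume $|\hat\psi|\leq1$. Parseval's identity for Fourier series then gives $\sum_i\langle\psi(\cdot-i),\varphi\rangle^2\leq\|\varphi\|_2^2$ for all $\varphi\in L^2$. Applied to linear combinations of translates of $q$, this shows that $(q\ast q)(x-y)-\sum_ih_i(x)h_i(y)$ is a covariance kernel. It is smooth, invariant under $\Z^d$, and tends to $0$ as $|x-y|\to\infty$.
\end{proof}

We will twice need to go around a small set of defects.

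\begin{lemma}\label{lem:grid}
Let $F\subset\R^d$ and $L,w>0$. Call $t\in\R$ \emph{free in direction $a$} if $|t-x_a|>w$ for all $x\in F$. Assume that in each direction the numbers which are not free have measure less than $L/2$. For $z\in\R^d$, let
\[
N:=\{x\in B_{2L}(z):\ x_a\text{ is free in direction }a\text{ for some }a\}.
\]
Then $N$ is connected, it is at distance at least $w$ from $F$, and it meets every connected subset of $B_{2L}(z)$ of diameter at least $L/2$.
\end{lemma}

\begin{proof}
The set $N$ is a union of hyperplane sections of the box, with at least one in each direction, and two sections in different directions intersect. Every interval of length $L/2$ contains a free number, which gives the last claim.
\end{proof}

\subsection{Construction of a dense cluster}

Fix $\ell>\ell_c$, and $\eps_0\in(0,1)$ such that $\ell':=\ell-\eps_0\sup\sum_ih_i>\ell_c$. For large $R$ we set
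\[
r:=\lceil(\log R)^{2/3}\rceil,\quad L:=\lceil(\log R)^2\rceil,\quad T:=\lceil d\log_2(17R)\rceil,\quad M:=\log\log R,\quad p:=e^{-2M^2}.
\]
Let $\varphi$ be the standard Gaussian density and $I:=[-M/3,M/3]$. Let $\xi^-$ have density $\varphi/(1-p)$ on $I$, density $\varphi-p\,\varphi(\cdot-M)/(1-p)$ on $I+M$, and density $\varphi$ elsewhere. Given $\xi^-$, let $\eta$ be a Bernoulli variable of parameter $p$ if $\xi^-\in I$, and let $\eta=0$ otherwise. Then $\xi^-+M\eta$ is a standard Gaussian. The distribution function of $\xi^-$ equals the Gaussian one outside $[-M/3,4M/3]$, and exceeds it by at most $p$ inside. Since $p\leq\eps_0\varphi(4M/3+1)$, the variable $\xi^-$ stochastically dominates a standard Gaussian minus $\eps_0$.

We split in this way each $\xi_i$ with $i\in B_{10R}$. For the other sites we put $\xi_i^-=\xi_i$ and $\eta_i=0$. We further write $\eta_i=\max(\eta_i^1,\dots,\eta_i^{T+1})$, where the \textit{layers} $\eta^t_i$ are conditionally independent. When they are not forced to vanish, their parameter $p'$ is given by $(1-p')^{T+1}=1-p$. Set
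\[
g_t:=\ell+f_0+\sum_i\Big(\xi_i^-+M\max_{1\leq s\leq t}\eta_i^s\Big)h_i,\qquad 0\leq t\leq T+1,
\]
the maximum being $0$ when $t=0$. Then $g_0\leq g_1\leq\dots\leq g_{T+1}=g$, and $g_0$ stochastically dominates $f+\ell'$.

A site $i\in B_{10R}$ is \textit{good} if $\xi_i^-\in I$ and $g_0\geq-M\min_{Q_0}h$ on $Q_i$. Otherwise it is \textit{bad}. If $i$ is good and $\eta_i^t=1$, then $g_t\geq0$ on $Q_i$. A \textit{bridge} is a nearest-neighbor path of at most $5dr$ good sites. It \textit{covers} the points of the corresponding cubes. A given layer equals $1$ on all the sites of a given bridge with conditional probability at least
\[
\pi:=(p')^{5dr}=R^{-o(1)}.
\]
With overwhelming probability the following holds for all $z\in\Z^d\cap B_{9R}$.
\begin{enumerate}[label=(G\arabic*)]
\item Some point $y_z\in B_r(z)$ lies in an unbounded component of $\{g_0\geq0\}$.
\item The box $B_{3L}(z)$ contains at most $\log R$ bad sites.
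\end{enumerate}
For (G1) we apply Theorem \ref{thm:severo} at level $\ell'$ and use $r^{d-1}\geq(\log R)^{4/3}$. For (G2), Lemma \ref{lem:gauss}(ii) and the independence of the $\xi_i^-$ show that $k$ given sites are all bad with probability at most $e^{-cM^2k}$. A box contains at most $e^{CMk}$ sets of $k$ sites, and we take $k=\lceil\log R\rceil$.

Assume (G1) and (G2). Let $N_z$ be the set given by Lemma \ref{lem:grid} for the bad sites of $B_{3L}(z)$ and $w=4r$. Then
\begin{equation}\label{eq:bridge}
\text{for }x\in N_z,\text{ any two points of }B_{2r}(x)\text{ are covered by a bridge contained in }B_{4r}(x).
\end{equation}

\begin{lemma}\label{lem:dense}
With overwhelming probability, some component $K$ of $\{g_T\geq0\}\cap B_{10R}$ comes within distance $r+1$ of every point of $B_{6R}$.
\end{lemma}

\begin{proof}
Let $R_t:=8R-tR/T$. Let $n_t$ be the number of components of $\{g_t\geq0\}\cap B_{10R}$ which contain a point $y_z$ with $z\in B_{R_t}$. All these components reach $\partial B_{10R}$, and $n_0\leq(17R)^d$. It is enough to show that w.o.p.\ $n_{t+1}\leq\max(1,n_t/2)$ for all $t<T$, since then $n_T=1$.

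Condition on $f_0$, $\xi^-$ and the first $t$ layers. We may assume that at time $t$ the points $y_z$ with $z\in B_{R_{t+1}}$ belong to at least two components. Let $\mathcal C$ be one of them, and let $\mathcal C'$ be the union of the other components counted by $n_t$. Every point of $B_{R_t-1}$ is within distance $r+1$ of $\mathcal C\cup\mathcal C'$. So any connected subset of $B_{R_t-1}$ which meets $\mathcal C$ and $\mathcal C'$ has a point within distance $r+1$ of both.

We apply this first to $\partial B_s$, for $s\in[R_{t+1}+4L,R_t-4L]$. Let $z$ be a lattice point nearest to the point obtained. Both $\mathcal C$ and $\mathcal C'$ join $B_{r+2}(z)$ to $\partial B_{2L}(z)$, so both meet $N_z$. We apply the observation again, now to $N_z$. By \eqref{eq:bridge}, there is a bridge within distance $3L$ of $\partial B_s$ which covers a point of $\mathcal C$ and a point of $\mathcal C'$.

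Varying $s$, we get $R/(10LT)$ disjoint bridges. Except with probability $\exp(-\pi R/(10LT))$, layer $t+1$ equals $1$ on one of them. By a union bound, w.o.p.\ this happens for every choice of $\mathcal C$. Then each component counted by $n_{t+1}$ contains two of the components counted by $n_t$.
\end{proof}

\subsection{Long paths are connected to the dense cluster}

We now condition on $f_0$, $\xi^-$ and the first $T$ layers, assuming that (G2) holds and that $K$ exists. The remaining randomness is the finite set $\omega:=\{i:\eta_i^{T+1}=1\}$. We write $\mathbf P$ for its law and $g^\omega$ for $g$. The field $g^\omega$ is increasing in $\omega$, and $K$ does not depend on $\omega$.

Fix integers $k,a'\geq1$ and a point $o\in B_{2R}$. Set $\eps:=R^{-a'}$ and $S_j:=3R+jR/k$. For $0\leq j\leq k$, let $F_j$ be the event that
\begin{itemize}
\item a path in $\{g^\omega\geq\eps\}$ joins $o$ to $\partial B_{S_j}$, and
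\item the component of $o$ in $\{g^\omega\geq-j\eps\}\cap B_{S_j}$ does not meet $K$.
\end{itemize}

\begin{lemma}\label{lem:absorb}
For $R\geq R_0(k,a')$ and $j<k$, we have $\mathbf P(F_{j+1})\leq R^{-1/2}\,\mathbf P(F_j)$.
\end{lemma}

\begin{proof}
We send mass from $F_{j+1}$ to $F_j$ by adding a bridge to $\omega$. Let $D:=\lceil R^{1/(4d)}\rceil$. For $z\in D\Z^d$ and for a path $\gamma$, define
\[
w(z):=2^{(|z|_\infty-S_j)/D},\qquad \Psi(\gamma):=\sum_{z\in D\Z^d:\ \gamma\cap B_D(z)\neq\emptyset}w(z).
\]
Since $h$ is a Schwartz function, for large $R$,
\begin{equation}\label{eq:tail}
\text{changing $\omega$ on a bridge in $B_{2D}(z)$ changes $g^\omega$ by at most $\eps$ outside $B_{3D}(z)$.}
\end{equation}

\textit{Mass sent.} Let $\omega\in F_{j+1}$. Choose a path $\gamma$ in $\{g^\omega\geq\eps\}$ which starts at $o$ and is stopped when it first hits $\partial B_{S_{j+1}-10D}$. Consider the points $z\in D\Z^d$ with $|z|_\infty\geq S_j+10D$ such that $\gamma$ meets $B_D(z)$. List them as $z_1,\dots,z_J$ in the order of their first visit, and set
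\[
\psi_s:=R^{d+1}+w(z_1)+\dots+w(z_s).
\]
The points with $|z|_\infty<S_j+10D$ have total weight at most $R^{d+1}$. So any initial piece of $\gamma$ which avoids $B_D(z_s)$ has $\Psi\leq\psi_{s-1}$. Just before it reaches $B_D(z_s)$, the path is in a neighboring box, whence $w(z_s)\leq4\psi_{s-1}$. It follows that
\begin{equation}\label{eq:sent}
\sum_{s=1}^J\frac{w(z_s)}{\psi_s}\geq c\log\frac{\psi_J}{\psi_0}\geq\frac{cR}{kD}.
\end{equation}
Let $y$ be a lattice point nearest to the first point of $\gamma$ in $B_D(z_s)$. Before reaching that point, $\gamma$ crosses from $\partial B_{2L}(y)$ to $B_L(y)$, so it visits some $x\in N_y$. Let $\gamma_s$ be the piece of $\gamma$ from $o$ to $x$, so that $\Psi(\gamma_s)\leq\psi_s$. By \eqref{eq:bridge}, some bridge $\sigma_s\subset B_{2D}(z_s)$ covers $x$ and a point of $K$. For each $s$ we send the mass $\mathbf P(\omega)w(z_s)/\psi_s$ from $\omega$ to $\omega\cup\sigma_s$. The box $B_{3D}(z_s)$ is disjoint from $B_{S_j}$, so \eqref{eq:tail} gives $\omega\cup\sigma_s\in F_j$.

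\textit{Mass received.} Fix $\tilde\omega$. Each transfer to $\tilde\omega$ comes with data $(\omega,z,\sigma,\gamma,\psi)$, where we drop the index $s$. Let $(\omega^*,z^*,\sigma^*,\gamma^*,\psi^*)$ be one with the smallest $\psi$. We claim that $\gamma^*$ meets $B_{7D}(z)$ for every transfer to $\tilde\omega$.

This is clear if $|z-z^*|_\infty\leq4D$. Otherwise $\sigma\cap\sigma^*=\emptyset$, so $\sigma^*\subset\omega$ and $g^\omega\geq0$ on the cubes of $\sigma^*$. If $\gamma^*$ avoided $B_{3D}(z)$, then \eqref{eq:tail} would give
\[
g^\omega\geq g^{\tilde\omega}-\eps\geq g^{\omega^*}-\eps\geq0\qquad\text{on }\gamma^*.
\]
Then $o$ would be connected to $K$ in $\{g^\omega\geq0\}\cap B_{S_{j+1}}$, contradicting $\omega\in F_{j+1}$. This proves the claim.

Hence the distinct points $z$ which occur have total weight at most $C\Psi(\gamma^*)\leq C\psi^*$. For a given $z$, the configuration $\omega$ is obtained from $\tilde\omega$ by removing part of a bridge contained in $B_{2D}(z)$. This leaves at most $D^dC^r$ choices, each with $\mathbf P(\omega)\leq\mathbf P(\tilde\omega)/\pi$. So $\tilde\omega$ receives at most $D^dR^{o(1)}\mathbf P(\tilde\omega)$. Comparing with \eqref{eq:sent}, we get $\mathbf P(F_{j+1})\leq D^{d+1}R^{-1+o(1)}\mathbf P(F_j)$, and $D^{d+1}\leq CR^{1/3}$.
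\end{proof}

\subsection{Proof of Proposition \ref{prop:unique}}

\begin{proof}[Case (E)]
Fix an integer $a\geq1$. Set $\lambda:=R^{-a-2d}$, $\eps:=\lambda/R$ and $k:=2a+2d(a+2d+3)$. The grid of mesh $\eps/(dR)$ has at most $CR^{d(a+2d+3)}$ points in $B_{2R}$. By Lemmas \ref{lem:gauss}, \ref{lem:dense} and \ref{lem:absorb}, the following holds with probability $1-O(R^{-a})$: the cluster $K$ exists, $F_k$ fails for all these grid points $o$, and on $B_{10R}$ we have $\Lambda\leq R$ and $|g|+|\nabla g|>\lambda$.

Define a continuous map $\Pi$ on $\{g\geq-k\eps\}\cap B_{9R}$ as follows. It fixes the points where $g\geq2\eps$. It moves each other point along the flow of $\nabla g/|\nabla g|^2$ until $g=2\eps$. Along the way $|\nabla g|\geq\lambda/2$, so points move by at most $2(k+2)/R\leq1$. If $g(x)\geq0$, then $x$ is joined to $\Pi(x)$ in $\{g\geq0\}$.

Let $x\in B_R$ be joined to $\partial B_{5R}$ by a path in $\{g\geq0\}$, and let $o$ be the grid point nearest to $\Pi(x)$. The segment from $o$ to $\Pi(x)$, followed by the image of the path, joins $o$ to $\partial B_{4R}$ in $\{g\geq\eps\}$. Since $F_k$ fails, the component of $o$ in $\{g\geq-k\eps\}\cap B_{4R}$ contains some $y\in K$. Its image under $\Pi$ connects $\Pi(o)$ to $\Pi(y)$ in $\{g\geq2\eps\}$. Thus $x$ lies in the component of $\{g\geq0\}\cap B_{10R}$ which contains $K$.

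As $a$ is arbitrary, w.o.p.\ all such points $x$ lie in one component of $\{g\geq0\}\cap B_{10R}$. Together with Theorem \ref{thm:severo}, this proves the proposition in case (E).
\end{proof}

\begin{proof}[Case (Z)]
Case (E) applies to $g$ and to $-g$. Let $X_+$ and $X_-$ be the unbounded components of $\{g\geq0\}$ and $\{g\leq0\}$. Every unbounded connected subset of $\{g=0\}$ lies in $X_+\cap X_-$.

Let $B$ be a closed box, and let two points be connected both in $\{g\geq0\}\cap B$ and in $\{g\leq0\}\cap B$. Apply the Mayer-Vietoris sequence to the cover of $B$ by $\{g>-\delta\}$ and $\{g<\delta\}$. Since $H_1(B)=0$, the two points are connected in $\{|g|\leq\delta\}\cap B$. A decreasing intersection of continua is connected, so they are connected in $\{g=0\}\cap B$. It follows that $X_+\cap X_-$ is connected, and that w.o.p.\ its intersection with $B_R$ is connected within $\{g=0\}\cap B_{10R}$.

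Let $V$ be the component of $\R^d\setminus X_+$ which contains the interior of $X_-$. By unicoherence of $\R^d$, the set $\partial V\subset\{g=0\}$ is connected. It is unbounded because $V$ and $X_+$ are, so $\partial V\subset X_+\cap X_-$. Any segment from $X_+$ to $X_-$ meets $\partial V$. Hence
\begin{equation}\label{eq:XZ}
X=X_+\cap X_-
\end{equation}
is the unique unbounded component of $\{g=0\}$, and it meets $B_R$ whenever $X_+$ and $X_-$ do.
\end{proof}

\section{Local control of the geometry}\label{sec:3}

In this section we compare functions on $X$ with functions on $\Z^d$. A continuous $v\in H^1_{\rm loc}(X)$ is called \textit{subharmonic} if $\int_X\nabla v\cdot\nabla\phi\,dm\leq0$ for every compactly supported $\phi\geq0$ in $H^1(X)$. It is \textit{harmonic} if $v$ and $-v$ are subharmonic. Test functions need not vanish on $\partial X$, so the Neumann condition is part of the definition.

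\subsection{Cells adapted to the necks}

For a small constant $c_0=c_0(d)$, define the \textit{local scale} at $x\in\R^d$ by
\[
\rr(x):=c_0\left(\sqrt{\frac{|g(x)|}{\Lambda(x)}}+\frac{|\nabla g(x)|}{\Lambda(x)}\right)\leq2c_0 .
\]
By Lemma \ref{lem:gauss}(iii), almost surely $\rr>0$ everywhere. For $x\in X$, let $\bar v(x)$ be the mean of $v$ on $X\cap B(x,\rr(x))$ with respect to $m$.

\begin{lemma}\label{lem:cell}
Let $x\in\R^d$ and $\rr=\rr(x)$. Then $\rr/2\leq\rr(y)\leq2\rr$ on $B(x,100\rr)$. If $x\in X$, then $m(X\cap B(x,s))$ is comparable to $s^n$ for $s\leq20\rr$, and
\begin{equation}\label{eq:cellP}
\int_{X\cap B(x,5\rr)}|v-\bar v(x)|^2\,dm\leq C\rr^2\int_{X\cap B(x,20\rr)}|\nabla v|^2\,dm .
\end{equation}
If moreover $v$ is subharmonic, then
\begin{equation}\label{eq:cellS}
v(x)\leq\bar v(x)+C\Big(\rr^{2-n}\int_{X\cap B(x,20\rr)}|\nabla v|^2\,dm\Big)^{1/2}.
\end{equation}
\end{lemma}

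\begin{proof}
Let $t:=\rr/c_0$ and $G(y):=g(x+ty)/(\Lambda(x)t^2)$. Then $|G(0)|^{1/2}+|\nabla G(0)|=1$, and $|\nabla^2G|\leq e$ for $|y|\leq1/2$. Hence $\rr(x+ty)=\rr\,(1+O(|y|^{1/2}))$, which gives the first claim.

If $|G(0)|\geq1/4$, then $G$ does not vanish for $|y|\leq1000c_0$. Otherwise $|\nabla G(0)|\geq1/2$, and in this ball $\{G=0\}$ is empty or is part of a graph of small slope. So for $x\in X$ there is a $2$-bi-Lipschitz chart from $\cM\cap B(x,100\rr)$ into a set $\mathbb H$, which is $\R^n$ or a closed half-space. Its image contains the ball of $\mathbb H$ of radius $50\rr$ around the image of $x$. In particular $\cM\cap B(x,20\rr)\subset X$.

The volume bound follows, and \eqref{eq:cellP} is the Poincar\'e inequality on a convex set. In the chart, and after reflection in $\partial\mathbb H$, the function $(v-\bar v(x))_+$ is a subsolution of a uniformly elliptic equation in divergence form. The local boundedness theorem \cite[Theorem 8.17]{GT} and \eqref{eq:cellP} then give \eqref{eq:cellS}.
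\end{proof}

For a bounded set $A$, let $A^+$ be its Euclidean $1$-neighborhood, and set
\[
\cR(A):=\int_{A^+}\rr(x)^{2-n-d}\,dx,\qquad\cD_A(v):=\int_{X\cap A^+}|\nabla v|^2\,dm .
\]
The first integral is with respect to Lebesgue measure on $\R^d$. It is comparable to the resistance of all the cells near $A$ put in series.

\begin{lemma}\label{lem:chain}
Let $\Gamma\subset X$ be bounded and connected, let $x,y\in\Gamma$, and let $A\subset\Gamma$ be measurable. Then
\begin{align}
|\bar v(x)-\bar v(y)|^2&\leq C\,\cR(\Gamma)\,\cD_\Gamma(v),\label{eq:chain1}\\
\int_A|v-\bar v(y)|^2\,dm&\leq C\big(1+m(X\cap A^+)\big)\,\cR(\Gamma)\,\cD_\Gamma(v).\label{eq:chain2}
\end{align}
If $v$ is subharmonic, then also
\begin{equation}\label{eq:chain3}
v(x)\leq\bar v(y)+C\big(\cR(\Gamma)\,\cD_\Gamma(v)\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By Vitali's lemma there are points $p_i\in\Gamma$, with scales $\rr_i:=\rr(p_i)$, such that the balls $B(p_i,\rr_i)$ cover $\Gamma$ and the balls $B(p_i,\rr_i/5)$ are disjoint. By Lemma \ref{lem:cell}, the balls $B(p_i,20\rr_i)$ have bounded overlap, and $\sum_i\rr_i^{2-n}\leq C\cR(\Gamma)$. If $p\in X\cap B(p_i,3\rr_i)$, then \eqref{eq:cellP} gives
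\[
|\bar v(p)-\bar v(p_i)|^2\leq C\rr_i^{2-n}\int_{X\cap B(p_i,20\rr_i)}|\nabla v|^2\,dm .
\]
This applies to $p=p_j$ when the two balls $B(p_i,\rr_i)$ and $B(p_j,\rr_j)$ intersect. Since $\Gamma$ is connected, $x$ and $y$ are linked by a chain of distinct balls in which consecutive ones intersect. The Cauchy-Schwarz inequality gives \eqref{eq:chain1}. For \eqref{eq:chain2}, sum \eqref{eq:cellP} and \eqref{eq:chain1} over the balls which meet $A$, and note that $\cR(\Gamma)\geq c$. Finally \eqref{eq:chain3} follows from \eqref{eq:cellS} and \eqref{eq:chain1}.
\end{proof}

\begin{lemma}\label{lem:area}
The variable $m(X\cap B_2)$ has finite moments of all orders.
\end{lemma}

\begin{proof}
Only case (Z) needs an argument. The area of a hypersurface is at most the sum, over the $d$ coordinate directions, of the integrated number of its intersections with lines in that direction. By Jensen's inequality, it suffices to consider the number $\mathcal N$ of zeros of $g$ on a fixed segment of length $4$. Cut the segment into $j$ equal intervals. If $\mathcal N>kj$, one interval contains $k$ zeros, and by Rolle's theorem $|g|\leq\|g\|_{\mathcal C^k}(4/j)^k$ at its left endpoint. Hence $\Prob(\mathcal N>kj)\leq\Prob(\|g\|_{\mathcal C^k}>j)+C_kj^{2-k}$, where the norm is taken on the segment and $k$ is arbitrary.
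\end{proof}

\subsection{Going around the necks}

The quantity $\cR(Q_0)$ has a heavy tail. The point of the next proposition is that its constants do not.

\begin{proposition}\label{prop:coarse}
There are points $x_z\in X$ and numbers $\rho_z\geq2$, indexed by $z\in\Z^d$ and depending on $f$ in a translation covariant way, such that $\rho_0$ has finite moments of all orders and the following holds. For $v\in H^1_{\rm loc}(X)$, set
\[
V(z):=\bar v(x_z),\qquad\theta_v(z):=\Big(\rho_z\int_{X\cap B_{\rho_z}(z)}|\nabla v|^2\,dm\Big)^{1/2}.
\]
\begin{enumerate}[label=(\alph*)]
\item We have $m(X\cap B_2(z))\leq\rho_z$, and $x_z$ and $X\cap Q_z$ lie in one component of $X\cap B_{\rho_z-1}(z)$.
\item If $z'$ is a neighbor of $z$, then $|V(z)-V(z')|\leq\theta_v(z)$.
\item If $v$ is subharmonic, then $v\leq V(z)+\theta_v(z)$ on $X\cap Q_z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be a large power of $2$ and $u:=\sqrt L$. Say that $L$ is \textit{regular} at $z$ if the following holds.
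\begin{itemize}
\item $\Lambda\leq L$ on $B_{10L}(z)$, and $X\cap B_{3L}(z)$ lies in one component of $X\cap B_{30L}(z)$.
\item For every $y\in\Z^d\cap B_{3L}(z)$, the set $X$ meets $B_u(y)$, and $X\cap B_{3u}(y)$ lies in one component $\mathcal C_y$ of $X\cap B_{30u}(y)$.
\item The set $F:=\{x\in B_{3L}(z):|g(x)|+|\nabla g(x)|\leq L^{-2d-1}\}$ is covered by at most $L^{1/4}$ translates of $B_u$.
\end{itemize}
By Proposition \ref{prop:unique} and Lemma \ref{lem:gauss}, this holds w.o.p.\ as $L\to\infty$. Let $L(z)$ be the least power of $2$, above a large constant, from which on all powers of $2$ are regular at $z$. It has moments of all orders.

For $L\geq L(z)$, let $N(z,L)$ be the set given by Lemma \ref{lem:grid} for $F$ and $w=40u$. Let $\Gamma(z,L)$ be the union of the $\mathcal C_y$ over the lattice points $y$ within sup-distance $1$ of $N(z,L)$. If $|y-y'|_\infty\leq2$, then $\mathcal C_y$ and $\mathcal C_{y'}$ both contain $X\cap B_u(y)\neq\emptyset$. So $\Gamma(z,L)$ is connected, and it contains $X\cap N(z,L)$. Its $1$-neighborhood lies in $B_{3L}(z)\setminus F$, where $\rr\geq cL^{-2d-2}$. Hence
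\begin{equation}\label{eq:RGamma}
\cR(\Gamma(z,L))\leq L^{C}.
\end{equation}
Let $|z-z'|\leq1$ and $L'\in\{L,2L\}$, with $L\geq L(z)$ and $L'\geq L(z')$. Then $N(z,L)$ and $N(z',L')$ intersect: take a free hyperplane of the first in direction $1$ and one of the second in direction $2$, both passing through $B_L(z)$. Therefore $\Gamma(z,L)$ and $\Gamma(z',L')$ intersect.

Choose $x_z\in\Gamma(z,L(z))$ in a measurable and covariant way. Let $L^*$ be the maximum of $L(\cdot)$ over $z$ and its neighbors. Let $\rho_z$ be the maximum of $m(X\cap B_2(z))$ and a large fixed power of $L^*$. Its moments are finite by Lemma \ref{lem:area}, and (a) holds. The union of the sets $\Gamma(z',L)$, for $|z'-z|\leq1$ and $L(z')\leq L\leq L^*$, is connected. So (b) follows from \eqref{eq:chain1} and \eqref{eq:RGamma}.

For (c), choosing two free hyperplanes in each direction shows that $N(z,L(z))$ contains the boundary of an open rectangular box $U\supset Q_z$. Let $a$ be larger than the supremum of $v$ on $X\cap\partial U$. Testing subharmonicity against $(v-a)_+\mathbf 1_U$ shows that this function has zero gradient. It vanishes, since $X$ is connected and unbounded. So the supremum of $v$ on $X\cap Q_z$ is at most its supremum on $X\cap\partial U\subset\Gamma(z,L(z))$. We conclude by \eqref{eq:chain3} and \eqref{eq:RGamma}.
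\end{proof}

\begin{remark}
The chain of cells used for (b) also gives a path in $X$ from $x_z$ to $x_{z'}$ of length at most $C\rho_z$. So the chemical distance between $x_0$ and $x_z$, divided by $|z|$, is bounded in every $L^k$. This holds in the level set as well as in the excursion set.
\end{remark}

\section{Homogenization and proof of the invariance principle}\label{sec:4}

We use the corrector method \cite{Koz,SS,BB,MP}. Its main step is to show that the corrector is uniformly sublinear. As in \cite{ADS,CD}, we derive this from a Moser iteration, and we conclude with a covering argument which appears in \cite{BS}. Our iteration is run on $\Z^d$ and stopped after $O(\log\log R)$ steps, so that it never sees the necks.

\subsection{A mean value inequality}

Call the box $B_{3R}(y)$ \textit{tame} if, with $z$ ranging over its lattice points,
\[
\max_z\rho_z\leq R^{1/(2d+4)}\qquad\text{and}\qquad R^{-d}\sum_z\rho_z^{d(d+2)}\leq7^d\,\E\big[\rho_0^{d(d+2)}\big].
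\]
Almost surely $\max_{z\in B_R}\rho_z=R^{o(1)}$. With the ergodic theorem, this shows that for fixed $y$ and $\eps>0$ the box $B_{3\eps R}(Ry)$ is almost surely tame for all large $R$.

Fix a tame box $B_{3R}(y)$ with $R$ large. For $s\in[R,2R]$ and $\phi:\Z^d\to\R$, write
\[
\|\phi\|_{p,s}:=\Big(R^{-d}\sum_{z\in\Z^d\cap B_s(y)}|\phi(z)|^p\Big)^{1/p},\qquad
I_s(v):=\Big(R^{-d}\int_{X\cap B_{s+\sqrt R}(y)}|\nabla v|^2\,dm\Big)^{1/2}.
\]
We use the exponents $b:=\frac{2d}{d-1}$ and $a:=\frac{2d-1}{d-1}$, so that $2<a<b$.

\begin{lemma}\label{lem:sobolev}
Let $\langle V\rangle$ be the mean of $V$ on $\Z^d\cap B_s(y)$. Then
\[
\|\theta_v\|_{b,s}\leq CR^{3/4}I_s(v)\qquad\text{and}\qquad\|V-\langle V\rangle\|_{b,s}\leq CR\,I_s(v).
\]
\end{lemma}

\begin{proof}
Write $\theta_v(z)=\rho_z^{(d+2)/2}e_v(z)$. For every $x\in\R^d$,
\begin{equation}\label{eq:overlap}
\sum_z\rho_z^{-d-1}\mathbf 1_{|x-z|_\infty\leq\rho_z+1}\leq C\sum_z(1+|x-z|)^{-d-1}\leq C .
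\end{equation}
Hence $\|e_v\|_{2,s}\leq CI_s(v)$. The inclusion $\ell^2\subset\ell^b$ gives $\|e_v\|_{b,s}\leq R^{1/2}\|e_v\|_{2,s}$, and $\rho_z^{(d+2)/2}\leq R^{1/4}$. This proves the first bound.

With $p=\frac{2d}{d+1}$, H\"older's inequality gives $\|\theta_v\|_{p,s}\leq\|\rho^{(d+2)/2}\|_{2d,s}\|e_v\|_{2,s}\leq CI_s(v)$. Since $\frac1b=\frac1p-\frac1d$, the second bound follows from Proposition \ref{prop:coarse}(b) and the Sobolev-Poincar\'e inequality in a box of $\Z^d$.
\end{proof}

\begin{proposition}\label{prop:moser}
Let $v\geq0$ be subharmonic. Set $v^*(z):=\sup_{X\cap Q_z}v$, with $\sup\emptyset=0$. Then
\[
\max_{z\in\Z^d\cap B_R(y)}v^*(z)\leq C\|v^*\|_{a,2R}.
\]
\end{proposition}

\begin{proof}
Let $R\leq s<s'\leq2R$ with $s'-s\geq3\sqrt R$. Proposition \ref{prop:coarse}(c) and Lemma \ref{lem:sobolev} give
\[
\|v^*\|_{b,s}\leq C\|V\|_{1,s}+CR\,I_s(v).
\]
We have $V(z)^2\leq\sum_{|z'-z|_\infty\leq\rho_z+1}v^*(z')^2$. So $\|V\|_{1,s}\leq C\|v^*\|_{2,s'}$, by the Cauchy-Schwarz inequality and \eqref{eq:overlap}. Next, for a Lipschitz cutoff function $\zeta$, testing against $\zeta^2v$ gives $\int\zeta^2|\nabla v|^2\,dm\leq4\int v^2|\nabla\zeta|^2\,dm$. With Proposition \ref{prop:coarse}(a) and H\"older's inequality, this yields
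\[
I_s(v)^2\leq\frac{C}{(s'-s)^2}\big\|\rho\,(v^*)^2\big\|_{1,s'}\leq\frac C{(s'-s)^2}\|\rho\|_{2d-1,s'}\|v^*\|_{a,s'}^2 .
\]
Altogether,
\[
\|v^*\|_{b,s}\leq\frac{CR}{s'-s}\|v^*\|_{a,s'} .
\]
Let $\gamma:=b/a>1$ and $s_j:=R(1+2^{-j})$. We apply this bound to the subharmonic functions $v^{\gamma^j}$ and get
\[
\|v^*\|_{a\gamma^{j+1},s_{j+1}}\leq(C2^j)^{\gamma^{-j}}\|v^*\|_{a\gamma^j,s_j}.
\]
We iterate up to the first $J$ such that $\gamma^J\geq\log R$. This is allowed, because $2^J$ is at most a power of $\log R$. The product of the constants is bounded, and the maximum of $v^*$ on $B_R(y)$ is at most $R^{d/(a\gamma^J)}\|v^*\|_{a\gamma^J,R}\leq C\|v^*\|_{a\gamma^J,R}$.
\end{proof}

\subsection{The corrector}

Call a random function or vector field on $X$ \textit{covariant} if its value at $x+z$ for the field $f$ equals its value at $x$ for the field $f(\cdot+z)$, for all $z\in\Z^d$. Let $\cH$ be the Hilbert space of covariant tangent vector fields $G$ with
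\[
\|G\|_{\cH}^2:=\E\int_{X\cap Q_0}|G|^2\,dm<\infty .
\]
Let $\cH_{\rm pot}$ be the closure of the set of those $G\in\cH$ which are gradients of covariant functions. Let $\mathsf x_1$ be the first coordinate function. By Lemma \ref{lem:area}, $\nabla\mathsf x_1\in\cH$.

The orthogonal projection of $\nabla\mathsf x_1$ on $\cH_{\rm pot}$ is almost surely a limit of gradients in $L^2_{\rm loc}(X)$. Since $X$ is connected, it equals $\nabla\chi$ for some $\chi\in H^1_{\rm loc}(X)$, defined up to an additive constant. Set $\Phi:=\mathsf x_1-\chi$. For $\phi\in\mathcal C_c^\infty(\R^d)$ and a bounded measurable $\Xi$, the function $\sum_z\Xi(f(\cdot+z))\,\phi(x-z)$ is covariant. Orthogonality to its gradient reads
\[
\E\Big[\Xi(f)\int_X\nabla\Phi\cdot\nabla\phi\,dm\Big]=0 .
\]
Thus $\Phi$ is almost surely harmonic. By elliptic regularity, it is smooth up to the boundary.

\begin{proposition}\label{prop:sublinear}
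Almost surely, $\sup_{x,x'\in X\cap B_R}|\chi(x)-\chi(x')|=o(R)$.
\end{proposition}

\begin{proof}
By stationarity and \eqref{eq:overlap}, $\E[e_v(0)^2]\leq C\|\nabla v\|_{\cH}^2$ whenever $\nabla v\in\cH$. So by Proposition \ref{prop:coarse}(b), for every $p<2$, the increment $\bar v(x_z)-\bar v(x_{z'})$ between two neighbors is bounded in $L^p$ by $C_p\|\nabla v\|_{\cH}$. If $v$ is covariant, this increment is an integrable difference of two identically distributed variables. It then has mean zero, as one sees by truncating them. By continuity, the increments of $z\mapsto\bar\chi(x_z)$ are stationary, belong to $L^p$ and have mean zero.

Fix $p\in(\frac{2d}{d+1},2)$. Interpolate $z\mapsto\bar\chi(x_z)$ in a piecewise affine way, and rescale space and values by $1/R$. By the ergodic theorem, the gradients of the resulting functions are almost surely bounded in $L^p(B_3)$ and converge weakly to $0$. The embedding $W^{1,p}(B_3)\subset L^b(B_3)$ is compact. Hence there are constants $c_R$ such that, with norms taken in the box centered at $0$,
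\[
\|\bar\chi(x_\cdot)-c_R\|_{b,2R}=o(R).
\]
Proposition \ref{prop:coarse}(c), applied to $\Phi$ and $-\Phi$, shows that on $X\cap Q_z$
\[
|\chi-c_R|\leq|\bar\chi(x_z)-c_R|+\theta_\Phi(z)+\rho_z+1 .
\]
The ergodic theorem bounds $I_{2R}(\Phi)$. So Lemma \ref{lem:sobolev} gives
\begin{equation}\label{eq:average}
\big\|\,|\chi-c_R|^*\big\|_{b,2R}=o(R).
\end{equation}
Fix a rational $\eps\in(0,1/2)$. Cover $B_R$ by the boxes $B_{\eps R/2}(Ry)$, with $y$ in a fixed finite subset of $B_1$. For large $R$ all the boxes $B_{3\eps R}(Ry)$ are tame. In each of them, apply Proposition \ref{prop:moser} to the subharmonic function
\[
v=|\Phi-Ry_1+c_R|=|(\mathsf x_1-Ry_1)-(\chi-c_R)| .
\]
By \eqref{eq:average}, $v\leq C\eps R+o(R)$ on $X\cap B_{\eps R/2}(Ry)$, where $C$ does not depend on $\eps$. Therefore $|\chi-c_R|\leq C\eps R+o(R)$ on $X\cap B_R$, and we let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:qip}}

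\begin{proof}
The manifold $X$ is complete. Its intrinsic balls are contained in Euclidean balls of the same radius, so their volume grows polynomially. By the volume criterion \cite[Theorem 4]{Stu}, $Y$ does not explode. It is symmetric with respect to $m$, and it has a positive transition density since $X$ is connected.

Let $[x]$ be the lattice point nearest to $x$. The process $(f(\cdot+[Y_t]),\,Y_t-[Y_t])$ is reversible for the finite measure $\Prob(df)\,\mathbf 1_{X\cap Q_0}(x)\,m(dx)$. It is ergodic. Indeed, an invariant set corresponds to a covariant subset of $X$ which is invariant under $Y$. Up to null sets, such a subset is empty or equal to $X$, and by ergodicity of $f$ the alternative is deterministic.

Let $\mathbf\Phi=(\Phi_1,\dots,\Phi_d)$ be the harmonic functions associated with the $d$ coordinates. Then $\mathbf\Phi(Y_t)$ is a continuous local martingale with brackets $\int_0^t\nabla\Phi_i\cdot\nabla\Phi_j(Y_s)\,ds$. By Birkhoff's theorem, these brackets divided by $t$ converge almost surely to the entries of the deterministic matrix
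\[
A_{ij}:=\frac{\langle\nabla\Phi_i,\nabla\Phi_j\rangle_{\cH}}{\E[m(X\cap Q_0)]}.
\]
This holds for almost every $f$ and $m$-almost every starting point. It extends to every starting point by the Markov property at time $1$. By the functional central limit theorem for continuous martingales, $\eps\mathbf\Phi(Y_{t/\eps^2})$ converges in law to a Brownian motion with covariance $A$.

Proposition \ref{prop:sublinear} says that $\mathbf\Phi(x)-x=o(|x|)$ as $x\to\infty$ in $X$. Thus $\sup_{s\leq t}|Y_s|\leq2\sup_{s\leq t}|\mathbf\Phi(Y_s)|+C(f)$, and $\eps Y_{t/\eps^2}$ has the same limit as $\eps\mathbf\Phi(Y_{t/\eps^2})$. Rotating $f$ rotates $X$ and $Y$ and preserves the law of $f$, so $A=\sigma^2\,\mathrm{Id}$. If $\sigma$ were $0$, then $\Phi_1$ would be constant. This is impossible, because $\Phi_1(x_z)\sim z_1$ as $z\to\infty$ along the first axis.

For transience, let $\mathsf j$ be a unit flow of finite energy from $0$ to infinity on $\Z^d$. Let $v$ be compactly supported, so that $V$ has finite support. Summing over the edges $zz'$ and using Proposition \ref{prop:coarse}(b) and \eqref{eq:overlap}, we get
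\[
|V(0)|^2\leq\Big(\sum_{zz'}|\mathsf j_{zz'}|\,\theta_v(z)\Big)^2\leq C\Big(\sum_{zz'}\mathsf j_{zz'}^2\,\rho_z^{d+2}\Big)\int_X|\nabla v|^2\,dm .
\]
The last sum has finite expectation. So $X\cap B(x_0,\rr(x_0))$ has positive capacity, and $Y$ is transient.
\end{proof}

\section{Necks and the Poincar\'e constant}\label{sec:5}

In this section we first bound the total resistance of the necks in a unit cube. We then show that the thinnest necks do create traps in $X$. The two bounds match.

\subsection{Counting the necks}

\begin{lemma}\label{lem:count}
Almost surely, $\max_{y\in\Z^d\cap B_{2R}}\cR(Q_y)\leq R^{\frac d2\max(1,n-2)+o(1)}$.
\end{lemma}

\begin{proof}
For $\tau\leq1$, let
\[
\mathcal N_\tau(y):=\tau^{-d}\,\mathrm{Leb}\{x\in Q_y:\ |g(x)|\leq\tau^2,\ |\nabla g(x)|\leq\tau\}.
\]
We claim that
\begin{equation}\label{eq:second}
\E[\mathcal N_\tau(y)^2]\leq C\tau^2\log(2/\tau).
\end{equation}
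For distinct $x,x'\in Q_y$, consider the Gaussian vector
\[
\Big(g(x),\ \nabla g(x),\ \frac{\nabla g(x')-\nabla g(x)}{|x'-x|}\Big).
\]
The spectral density of $f$ is positive near $0$. The analytic functions $1$, $\lambda_i$ and $\lambda_i(e^{2\pi\mathrm i\lambda\cdot(x'-x)}-1)$ of the frequency $\lambda$, for $1\leq i\leq d$, are linearly independent. So the vector is non-degenerate. As $x'\to x$ in a direction $e$, it tends to $(g,\nabla g,\partial_e\nabla g)(x)$, which is non-degenerate for the same reason. By compactness its density is uniformly bounded. Hence $x$ and $x'$ both belong to the set defining $\mathcal N_\tau(y)$ with probability at most $C\tau^{d+2}\min(1,\tau/|x-x'|)^d$. Integrating over $x$ and $x'$ gives \eqref{eq:second}.

Fix $\delta>0$, and let $t:=|g|^{1/2}+|\nabla g|$ and $\tau_0:=R^{-d/2-\delta}$. We may assume that $\Lambda\leq2\log R$ on $B_{4R}$, so that $\rr\geq ct/\log R$ there. If $t(x)\leq\tau_0$ at some $x\in Q_y\cap B_{3R}$, then $t\leq C\tau_0$ on $B(x,\tau_0/\log R)$, and $\mathcal N_{C\tau_0}(y)\geq c(\log R)^{-d}$. So \eqref{eq:second} and Markov's inequality show that, with probability $1-O(R^{-\delta})$,
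\[
t>\tau_0\text{ on }B_{3R},\qquad\mathcal N_\tau(y)\leq R^{d/2+\delta}\tau\quad\text{for all }y\in\Z^d\cap B_{3R}\text{ and all dyadic }\tau\in[\tau_0,1].
\]
We split the integral defining $\cR(Q_y)$ according to the dyadic size of $t$. On this event we find
\[
\cR(Q_y)\leq(\log R)^C\Big(1+\sum_\tau\tau^{2-n}R^{d/2+\delta}\tau\Big)\leq R^{d/2+2\delta}\max(1,\tau_0^{3-n}).
\]
We conclude by the Borel-Cantelli lemma along dyadic $R$, letting $\delta\to0$.
\end{proof}

\subsection{Construction of traps}

Write $x=(x_1,x')\in\R\times\R^{d-1}$ and $a_\pm:=(\pm2,0)$. With $h$ as in Lemma \ref{lem:decomp}, set
\[
\mathsf p(x):=x_1^2(1+x_1)-(1-x_1)|x'|^2,\qquad G_0:=\mathsf p\,h .
\]
The set $\{\mathsf p\geq0\}$ consists of a bounded pocket in $\{-1\leq x_1\leq0\}$ and of an unbounded piece in $\{x_1\geq0\}$. They touch at the origin, where the Hessian of $G_0$ is $2h(0)\,\mathrm{diag}(1,-1,\dots,-1)$. Moreover $\mathsf p\geq4$ on $\{x_1\geq2\}$ and $\mathsf p\leq-4$ on $\{x_1\leq-2\}$.

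Fix a small $\delta_0>0$. If $\|G-G_0\|_{\mathcal C^3(B_3)}\leq\delta_0$, then $G$ has a unique critical point $\mathbf s=\mathbf s(G)$ near the origin. We denote its critical value by $\kappa(G)$. The derivative of $\kappa$ in a direction $\phi$ is $\phi(\mathbf s)$.

\begin{definition}
Let $A>0$ be a constant, to be fixed in Lemma \ref{lem:traps}. A site $i\in\Z^d$ is a \textit{$\tau$-trap} if $G:=g(i+\cdot)/A$ satisfies the following:
\begin{itemize}
\item $\|G-G_0\|_{\mathcal C^3(B_3)}\leq\delta_0$ and $0<\kappa(G)\leq\tau^2$;
\item $a_+$ lies in an unbounded component of $\{G\geq0\}$ and, in case (Z), $a_-$ lies in an unbounded component of $\{G\leq0\}$.
\end{itemize}
We let $\tau(R)$ be the infimum of the $\tau$ such that $B_R$ contains a $\tau$-trap.
\end{definition}

\begin{lemma}\label{lem:test}
If $i$ is a $\tau$-trap and $\tau$ is small, then there is a Lipschitz function $v:X\to[0,1]$, supported in a subset of $B_2(i)$ of diameter at most $4$, such that
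\[
m(v=1)\geq c,\qquad m(0<v<1)\leq C\tau^n,\qquad\int_X|\nabla v|^2\,dm\leq C\tau^{n-2}.
\]
\end{lemma}

\begin{proof}
Take $i=0$. Consider the cylinder $U:=\{-2\leq x_1\leq\mathbf s_1,\ |x'|\leq1\}$. The functions $G_0$ and $G$ are negative on its lateral boundary and on its face $\{x_1=-2\}$. So the function $v$ equal to $\min(1,(\mathbf s_1-x_1)/\tau)$ on $U$ and to $0$ elsewhere is Lipschitz on $\cM$.

In the slice $U\cap\{x_1\geq\mathbf s_1-\tau\}$ we have $G<0$ outside a small fixed ball around $\mathbf s$. Inside this ball $G(\mathbf s+y)\leq\tau^2+Cy_1^2-c|y'|^2$. So $\cM$ meets the slice only within $B(\mathbf s,C\tau)$. Near $\mathbf s$ none of the derivatives $\partial_j^2G$ vanishes, so a line parallel to an axis contains at most two zeros of $G$ there. In both cases we get $m(\cM\cap B(\mathbf s,C\tau))\leq C\tau^n$. As $|\nabla v|\leq1/\tau$, the last two bounds follow.

It remains to see that the pocket belongs to $X$. The function $G$ is positive on the segment $[-0.6,2]\times\{\mathbf s'\}$. Near $\mathbf s$ this is because $\kappa(G)>0$ and $\partial_1^2G>0$, and elsewhere it is because $G_0\geq c$. For $x_1\in[-0.6,-0.4]$, we have $G>0$ when $|x'|\leq0.2$. For these $x_1$, the function $G_0$ changes sign exactly once, and transversally, on each radial segment from the axis to the lateral boundary of $U$. The same is then true of $G$. This part of the pocket is thus connected to $a_+$ in $\{G\geq0\}$, and its boundary is also connected to $a_-$ in $\{G\leq0\}$. Using \eqref{eq:XZ} in case (Z), we obtain a subset of $X$ of measure at least $c$ on which $v=1$.
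\end{proof}

\begin{lemma}\label{lem:traps}
For a suitable $A$, almost surely $\tau(R)\leq R^{-d/2+o(1)}$ and $\liminf_{R\to\infty}R^{d/2}\tau(R)=0$.
\end{lemma}

\begin{proof}
\textit{Step 1: approximate traps have positive probability.} Choose $\eps_1>0$ with $\ell-\eps_1>\ell_c$ and, in case (Z), with $-\ell-\eps_1>\ell_c$. In what follows, the statements about negative values of $g$ concern case (Z) only. We show that for some $A$, and for every $\delta_1>0$, the following event $\mathcal O$ has positive probability:
\begin{itemize}
\item $\|g/A-G_0\|_{\mathcal C^3(B_3)}\leq\delta_0/2$ and $|\kappa(g/A)|\leq\delta_1$;
\item $a_+$ and $a_-$ lie in unbounded components of $\{g\geq\eps_1\}$ and $\{g\leq-\eps_1\}$ respectively.
\end{itemize}
By the slab statement of Theorem \ref{thm:severo} and by symmetry, the sets $\{g\geq\eps_1,\ x_1\geq2\}$ and $\{g\leq-\eps_1,\ x_1\leq-2\}$ almost surely have unbounded components. For large $N$, with positive probability such components meet $B_N$ and $\|g\|_{\mathcal C^3(B_N)}\leq N$. On this event consider
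\[
\tilde g:=g+(A\mathsf p+t)h,\qquad|t|\leq t_0:=(N+1)/h(0).
\]
Take $A$ large. On $\{|x_1|\geq2\}$ the added function has the sign of $x_1$, and inside $B_N$ it is there larger than $N+\eps_1$ in absolute value. So the two components survive, and they get connected to $a_+$ and $a_-$. Also $\tilde g/A=G_0+O(1/A)$ in $\mathcal C^3(B_3)$. Hence $\mathbf s(\tilde g/A)=O(1/A)$ and
\[
A\,\kappa(\tilde g/A)=g(0)+th(0)+O(1/A).
\]
This continuous function of $t$ changes sign on $[-t_0,t_0]$. So $\tilde g\in\mathcal O$ for some rational $t$. For one fixed $t$ this has positive probability, and the Cameron-Martin theorem gives $\Prob(\mathcal O)>0$.

\textit{Step 2: a small resampling.} We use the decomposition of Lemma \ref{lem:decomp}. Let $h_*:=\min_{B_3}h$. Choose a sublattice $\mathbb L=N'\Z^d$ so sparse that $\sum_{j\in\mathbb L\setminus\{0\}}\sup_{B_3}h_j\leq h_*/4$. Choose $\delta_2>0$ so small that $\sum_{j\in\mathbb L}\zeta_jh_j$ has $\mathcal C^3$ norm at most $\min(A\delta_0/2,\eps_1)$ whenever all $|\zeta_j|\leq\delta_2$. Take $\delta_1:=\delta_2h_*/(4A)$.

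Call $i\in\mathbb L$ a \textit{candidate} if $g(i+\cdot)\in\mathcal O$ and $|\xi_i|\leq C'$. For large $C'$ this has positive probability. By the ergodic theorem, $B_R$ almost surely contains at least $cR^d$ candidates for all large $R$.

Independently for each $j\in\mathbb L$, we make one Metropolis step. That is, we draw $U_j$ uniformly in $[-\delta_2,\delta_2]$. With probability $\min(1,\varphi(\xi_j+U_j)/\varphi(\xi_j))$ we accept it and set $\zeta_j:=U_j$, and otherwise we set $\zeta_j:=0$. The field $g':=g+\sum_j\zeta_jh_j$ has the law of $g$, so it suffices to prove the lemma for $g'$. From now on we condition on $(f_0,\xi)$.

A candidate $i$ is a $\tau$-trap of $g'$ as soon as $\kappa_i:=\kappa(g'(i+\cdot)/A)$ lies in $(0,\tau^2]$. By our choices,
\begin{equation}\label{eq:dominant}
\frac{h_*}A\leq\frac{\partial\kappa_i}{\partial\zeta_i}\leq C,\qquad\sum_{j\neq i}\Big|\frac{\partial\kappa_i}{\partial\zeta_j}\Big|\leq\frac{h_*}{4A}.
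\end{equation}
Whatever the other $\zeta_j$ are, $\kappa_i$ therefore sweeps an interval containing $[-\delta_1,\delta_1]$ as $\zeta_i$ runs over $[-\delta_2,\delta_2]$. The law of $\zeta_i$, restricted to acceptance, has a density between $c$ and $C$ on this range. Hence, given the other $\zeta_j$ and for small $\tau$,
\begin{equation}\label{eq:tune}
\Prob\big(U_i\text{ is accepted and }\kappa_i\in[\tau^2/3,2\tau^2/3]\big)\ \text{ is comparable to }\tau^2 .
\end{equation}

\textit{Step 3: conclusion.} Fix a small $\delta>0$ and set $\tau^2:=R^{-d+(d+1)\delta}$. Choose a set $\mathcal I$ of $cR^{d-d\delta}$ candidates in $B_R$ with mutual distances at least $R^\delta$, and condition also on the $\zeta_j$ with $j\notin\mathcal I$. For $i\in\mathcal I$, let $\tilde\kappa_i$ be the value of $\kappa_i$ when $\zeta_j$ is set to $0$ for all $j\in\mathcal I\setminus\{i\}$. The $\tilde\kappa_i$ are independent. Since $h$ is a Schwartz function, $|\tilde\kappa_i-\kappa_i|=o(\tau^2)$. By \eqref{eq:tune}, $B_R$ contains a $\tau$-trap except with probability $\exp(-cR^\delta)$. The Borel-Cantelli lemma gives the first claim.

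Now fix $\eps\in(0,1)$ and set $\tau:=\eps R^{-d/2}$. Count the candidates of $B_R$ for which the event in \eqref{eq:tune} occurs. The mean of this number is comparable to $\eps^2$. By \eqref{eq:dominant}, the event at two sites $i\neq j$ confines $(\zeta_i,\zeta_j)$ to a set of diameter $C\tau^2$, so it has probability at most $C\tau^4$. The second moment is thus at most $C\eps^2$, and $\tau(R)\leq\eps R^{-d/2}$ with probability at least $c\eps^2$ for all large $R$. It follows that $\liminf R^{d/2}\tau(R)\leq\eps$ with positive probability. This lower limit is invariant under lattice translations, hence almost surely constant. So it is $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poincare}}

\begin{proof}
We begin with the upper bound. For large $R$ the box $B_{3R}$ is tame. Let $v\in H^1_{\rm loc}(X)$ and $\cD:=\int_{X\cap B_{2R}}|\nabla v|^2\,dm$. With $z$ ranging over $\Z^d\cap B_{R+1}$,
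\[
\int_{X\cap B_R}|v-\langle V\rangle|^2\,dm\leq2\sum_z\rho_z|V(z)-\langle V\rangle|^2+2\sum_z\int_{X\cap Q_z}|v-V(z)|^2\,dm .
\]
Since $\frac1d+\frac2b=1$, H\"older's inequality and Lemma \ref{lem:sobolev} bound the first sum by
\[
R^d\,\|\rho\|_{d,R+1}\,\|V-\langle V\rangle\|_{b,R+1}^2\leq CR^2\,\cD .
\]
For the second sum we apply \eqref{eq:chain2}, taking for $\Gamma$ the component given by Proposition \ref{prop:coarse}(a). As $\max\rho_z=R^{o(1)}$, this sum is at most $R^{o(1)}\max_{y\in\Z^d\cap B_{2R}}\cR(Q_y)\,\cD$. By Lemma \ref{lem:count},
\begin{equation}\label{eq:upper}
\cP(R)\leq CR^2+R^{\frac d2\max(1,n-2)+o(1)}.
\end{equation}
The second exponent is $3/2$ if $d=3$, and it is $d(n-2)/2\geq2$ if $d\geq4$.

We turn to the lower bounds. By the ergodic theorem, the measure $R^{-d}m$ on $X$, rescaled in space by $1/R$, converges to a positive multiple of Lebesgue measure. The test function $\mathsf x_1$ therefore gives $\cP(R)\geq cR^2$. With \eqref{eq:upper}, this proves (i).

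Let $d\geq4$, and let $v$ be the function given by Lemma \ref{lem:test} for a $\tau$-trap in $B_{R/2}$, with $\tau\leq2\tau(R/2)$. It equals $1$ on a subset of $X\cap B_R$ of measure at least $c$, and $0$ on another such subset. Hence
\[
\cP(R)\geq c\,\tau(R/2)^{2-n}.
\]
Lemma \ref{lem:traps} and \eqref{eq:upper} now give (ii).

Finally let $n\geq4$, so that $R^2\tau^{n-2}\to0$ for the same trap. By the spectral theorem and Lemma \ref{lem:test},
\[
\int_Xv(x)\,E_x[v(Y_{R^2})]\,dm(x)\geq\int_Xv^2\,dm-\frac{R^2}2\int_X|\nabla v|^2\,dm=(1-o(1))\int_Xv\,dm .
\]
So $E_x[v(Y_{R^2})]\geq1-o(1)$ at some point $x$ of the support of $v$. This support has diameter at most $4$, which proves (iii).
\end{proof}

\end{document}
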